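\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,array}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Gad}{G_{\mathrm{ad}}}
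\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Twist Flows and Rational Representations of Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a field $k$ of characteristic zero. We prove that the main component of the variety of representations of a closed surface group in $G$ is unirational over $k$. If $k\subset\R$ is a number field and $G$ is semisimple and splits over $\R$, we prove that the representations with values in $G(k)$ are dense in every Hitchin component. Both results hold in every genus $g\geq 2$, in every Lie type, and for every $k$-form, including the anisotropic ones.

The proofs modify local systems by cutting and regluing along simple closed curves. We show that these modifications reach all nearby representations if one starts from a suitable local system for the normalizer of a maximal torus. In genus at least three, the locus where they fail to do so has codimension at least two.
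\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\pi_g$ be the fundamental group of a closed oriented surface of genus $g\geq 2$, and let $G$ be a connected reductive group over a field $k$ of characteristic zero. The representation variety $R_g(G)=\Hom(\pi_g,G)$ is the set of solutions of the equation
\begin{equation}\label{eq:relation}
[a_1,b_1]\cdots[a_g,b_g]=1
\end{equation}
in $G^{2g}$. There are two basic questions about its rational points. Can the solutions be parametrized by rational functions over $k$? If $k\subset\R$, can the real solutions of geometric interest, the Fuchsian representations and more generally the Hitchin representations of \cite{Hitchin}, be approximated by solutions in $G(k)$?

Takeuchi \cite{Takeuchi} answered the second question for $SL_2$ over $\Q$. Rapinchuk, Benyash-Krivetz and Chernousov \cite{RBC} proved that $R_g(GL_n)$ is rational and that $R_g(SL_n)$ is unirational over $\Q$. It follows from their work that representations in $SL_n(\Q)$ are dense in the Hitchin component. Audibert and Zshornack \cite{AZ} found a dynamical proof of this density for $g\geq 3$, and extended it to some other groups, among them $Sp_{2n}$ and $G_2$. In this paper we answer both questions affirmatively, with no restriction on the genus, the Lie type or the $k$-form.

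The main difficulty is that $G$ may be anisotropic, as it is for the groups defining cocompact arithmetic lattices. In that case $G(k)$ has no nontrivial unipotent elements and $G$ has no flags defined over $k$. This rules out the coordinates of Fock and Goncharov \cite{FG}. It also rules out the constructions of \cite{GMN,IM}, which obtain $G$-local systems from local systems for the normalizer $N$ of a maximal torus by regluing with unipotent automorphisms. However, one can always cut along a simple closed curve and reglue by an element of the centralizer of its monodromy. We call this a \emph{twist}.

\begin{example}[Twisting a handle]\label{ex:handle}
Let $G$ be the group of Hamilton quaternions of norm one, considered over $\Q$, and let $a,b\in G(\Q)$ be non-central. If $t$ commutes with $a$ then $[a,bt]=[a,b]$. The possible $t$ form a conic with a rational point, so we get a rational curve of pairs with the same commutator. We can next replace $a$ by $as$, where $s$ commutes with $bt$, and so on. Each step adds a parameter. The questions are whether these parameters eventually fill out the space of solutions, and which real solutions they reach.
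\end{example}

Twists define the flows studied by Goldman \cite{Goldman86}. Pickrell and Xia \cite{PX} showed, in their work on ergodicity for compact groups, that twists are infinitesimally transitive at generic points. The idea of approximating twist flows by rational twists is that of \cite{AZ}. There the necessary transitivity comes from the rigidity theorem of Bridgeman, Canary and Labourie \cite{BCL} for $SL_n(\R)$ in genus at least three. We replace that input by two algebraic statements. The first is an explicit computation at $N$-local systems (Theorem \ref{thm:coxeter}). The second is that there are no walls which twists cannot cross (Theorem \ref{thm:codim} and Proposition \ref{prop:hitchinwalls}).

\subsection{Unirationality}

The \emph{main component} of $R_g(G)$ is the connected component containing the trivial representation. It is geometrically irreducible, and it is all of $R_g(G)$ if the derived group of $G$ is simply connected.

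\begin{theorem}[Theorem \ref{thm:unirational}]
Let $G$ be a connected reductive group over a field $k$ of characteristic zero, and let $g\geq2$. The main component of $R_g(G)$ is unirational over $k$. If $k$ is algebraically closed, every component of $R_g(G)$ is unirational.
\end{theorem}

\subsection{Hitchin Components}

The following is our main result. Hitchin representations are recalled in Definition \ref{def:hitchin}.

\begin{theorem}[Theorem \ref{thm:hitchin}]
Let $k\subset\R$ be a number field, let $G$ be a connected semisimple $k$-group which splits over $\R$, and let $g\geq2$. Every Hitchin representation $\pi_g\to G(\R)$ is a limit of Hitchin representations with image in $G(k)$.
\end{theorem}

For a non-split form, the existence of even one Hitchin representation $\pi_g\to G(k)$ in a given genus is part of the statement. Such a group need not contain any form of $SL_2$ or $PGL_2$ defined over $k$.

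\subsection{Other Real Components}

Write $R_g^{\sm}$ for the smooth locus of $R_g(G)$. On an arbitrary real component we obtain a statement of the kind predicted by Mazur's conjecture \cite{Mazur}.

\begin{theorem}[Theorem \ref{thm:mazur} and Corollary \ref{cor:compact}]
Let $k\subset\R$ be a number field and let $G$ be a simply connected semisimple $k$-group.
\begin{enumerate}
\item Let $g\geq3$. There is a closed subvariety of $R_g(G)$, of codimension at least two, with the following property. If a connected component of $R_g^{\sm}(\R)$ contains one $k$-point outside this subvariety, then $k$-points are dense in that component.
\item Let $g\geq2$. If $G(\R)$ is compact, then $\Hom(\pi_g,G(k))$ is dense in $\Hom(\pi_g,G(\R))$.
\end{enumerate}
\end{theorem}

Density on all real components is false in general, as Example \ref{ex:su21} shows. We do not determine whether every component of $R_g^{\sm}(\R)$ has a rational point, nor whether $R_g(G)$ is rational.

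\subsection{Outline}

Section \ref{sec:background} collects the facts we use about representation varieties, and introduces twists and the distribution they generate. In Section \ref{sec:lie} we compute this distribution at $N$-local systems built from Coxeter elements. Section \ref{sec:unirational} deduces unirationality. In Section \ref{sec:divisors} we study divisors preserved by all twists. Section \ref{sec:real} contains the approximation theorems.

\subsection{Conventions and Notation}

Unless we say otherwise, $G$ is semisimple and simply connected. Geometric statements are proved over $\C$. They then hold over every algebraically closed field of characteristic zero, since over such a field $G$ is split. Density of a set of real points refers to the classical topology.

\subsubsection{Algebraic groups}
\begin{itemize}
\item $\fg$ is the Lie algebra of $G$, $\kappa$ is its Killing form, $d=\dim G$, and $r$ is the rank.
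\item $\Gad$ is the adjoint group. It acts on $G$ by conjugation.
\item $Z_G(y)$ is the centralizer of an element or a tuple $y$, $Z_G(y)^\circ$ is its identity component in the Zariski topology, and $\fz(y)$ is its Lie algebra.
\item \emph{Regular} always means regular and semisimple.
\item $T$ is a maximal torus, $N$ its normalizer, $W=N/T$, and $\fg=\ft\oplus\fm$, where $\fm$ is the sum of the root spaces.
\end{itemize}

\subsubsection{Tuples}
We put $[a,b]=aba^{-1}b^{-1}$. Let $p=(a_1,b_1,\dots,a_m,b_m)\in G^{2m}$.
\begin{itemize}
\item The pair $(a_i,b_i)$ is the $i$-th \emph{handle} of $p$.
\item $h_i=[a_i,b_i]$ and $x_i=b_ia_i^{-1}b_i^{-1}$, so that $h_i=a_ix_i$.
\item $c_i=x_ia_{i+1}$ for $1\leq i<m$.
\item $\mu_m(p)=h_1\cdots h_m$, and $R_g=R_g(G)=\mu_g^{-1}(1)$.
\end{itemize}

\section{Representation Varieties and Twists}\label{sec:background}

In this section we recall standard material and define the open set $U_m\subset G^{2m}$ which is studied in the rest of the paper.

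\subsection{Representation Varieties}

\begin{lemma}[Goldman \cite{Goldman84}]\label{lem:submersion}
The map $\mu_m$ is submersive at $p$ if and only if $\fz(p)=0$.
\end{lemma}

\begin{theorem}[Li \cite{Li}]\label{thm:li}
Let $G$ be any connected complex semisimple group and let $g\geq2$. The connected components of $R_g(G)$ are irreducible of dimension $(2g-1)d$. They are indexed by $\pi_1(G)$, through the value of the left side of \eqref{eq:relation} in the simply connected cover.
\end{theorem}

Thus $R_g$ is irreducible when $G$ is simply connected, and $R_g^{\sm}$ is the locus where $\fz(p)=0$. The only arithmetic input is the following.

\begin{theorem}\label{thm:groups}
Let $H$ be a connected linear algebraic group over a field $k$ of characteristic zero.
\begin{enumerate}
\item $H$ is unirational over $k$ \cite[Theorem 18.2]{Borel}.
\item If $k\subset\R$ is a number field, then $H(k)$ is dense in $H(\R)$ \cite[Theorem 7.7]{PR}.
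\end{enumerate}
\end{theorem}

Note that part (2) applies to all connected components of the Lie group $H(\R)$.

\subsection{Twists}

\begin{construction}[Twists]\label{con:twist}
Let $\gamma$ be one of the $3m-1$ functions $a_i,b_i,c_i\colon G^{2m}\to G$. For $t\in Z_G(\gamma(p))$, define $\tau_\gamma(t)p$ by the following substitutions, all other entries being unchanged:
\[
\begin{array}{c|l}
\gamma & \text{substitution}\\ \hline
a_i & b_i\mapsto b_it\\
b_i & a_i\mapsto a_it\\
c_i & b_i\mapsto tb_i,\quad a_{i+1}\mapsto ta_{i+1}t^{-1},\quad b_{i+1}\mapsto b_{i+1}t^{-1}.
\end{array}
\]
The first two, which we call \emph{handle twists}, preserve every $h_j$. The third conjugates $x_i$ and $a_{i+1}$ by $t$ and fixes $x_{i+1}$. Hence it preserves $c_i$ and $h_ih_{i+1}=a_ic_ix_{i+1}$. So every twist $\tau_\gamma(t)$ preserves both $\gamma$ and $\mu_m$.
\end{construction}

For a conjugation invariant regular function $f$ on $G$, define $\nabla f\colon G\to\fg$ by
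\[
\kappa(\nabla f(y),Y)=\frac{d}{ds}\Big|_{s=0}f(ye^{sY}).
\]
This map is equivariant, so $\nabla f(y)\in\fz(y)$. If $y$ is regular then $Z_G(y)$ is a maximal torus, and every element of $\fz(y)$ has the form $\nabla f(y)$ \cite{Steinberg}.

\begin{definition}[Twist flows, \cite{Goldman86}]
The \textbf{twist flow} of $(\gamma,f)$ is
\[
(s,p)\longmapsto \tau_\gamma\big(\exp(s\nabla f(\gamma(p)))\big)\,p .
\]
It is the flow of a complete algebraic vector field $V_{\gamma,f}$ on $G^{2m}$.
\end{definition}

\begin{definition}\label{def:U}
Let $\cD_p\subset\ker d\mu_m$ be the span of the values at $p$ of the fields $V_{\gamma,f}$ and of their iterated Lie brackets. We put
\[
U_m=\{p\in G^{2m} : \fz(p)=0,\ \dim\cD_p=(2m-1)d\},\qquad R_g^\circ=R_g\cap U_g .
\]
\end{definition}

By Lemma \ref{lem:submersion}, $U_m$ is the locus where $\mu_m$ is submersive and $\cD=\ker d\mu_m$. It is Zariski open, defined over $k$, and stable under simultaneous conjugation.

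\begin{lemma}\label{lem:flows}
Twist flows have the following properties.
\begin{enumerate}
\item They preserve $\cD$ and $U_m$. They also preserve each irreducible component of $G^{2m}\setminus U_m$ and of $R_g\setminus R_g^\circ$.
\item If $\gamma(p)$ is regular, then every $\tau_\gamma(t)p$ is the image of $p$ under a complex twist flow for $\gamma$.
\item Compositions of complex twist flows act transitively on each connected component of $U_m\cap\mu_m^{-1}(h)$. If $G$ is defined over $\R$, compositions of real twist flows act transitively on each connected component of $R_g^\circ(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The iterated brackets generate a finitely generated $\C[G^{2m}]$-module, which is stable under bracketing with $V_{\gamma,f}$. The pullbacks of a set of generators by the flow therefore satisfy a linear differential equation, and so the flow preserves $\cD$. It preserves $\mu_m$, and hence $U_m$. A connected group of biholomorphisms which preserves an algebraic set preserves its irreducible components. This proves (1).

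Part (2) holds because the exponential map of a complex torus is surjective. Part (3) is the Chow--Rashevskii theorem \cite{Chow}.
\end{proof}

\section{Lie Theory and $N$-local Systems}\label{sec:lie}

In this section we exhibit explicit points of $U_m$. Their entries lie in $N$. The pairs we use are those which appear in Got\^o's proof \cite{Goto} that every element of a compact semisimple group is a commutator.

\subsection{Coxeter Elements}

Fix a Coxeter element $w\in W$. It has no nonzero fixed vector in $\ft$, and it has exactly $r$ orbits on the set of roots \cite{Kostant}. Let $N_w\subset N$ be the coset of $T$ lying over $w$. The first assertion of the next lemma is due to Kostant \cite{Kostant}.

\begin{lemma}\label{lem:span}
Every $n\in N_w$ is regular. Moreover
\[
\sum_{n\in N_w}\fz(n)=\fm .
\]
\end{lemma}

\begin{proof}
A power of $n$ lies in $T$, so $n$ is semisimple. For an orbit $O$ of $w$ on the roots, let $\fm_O$ be the sum of the corresponding root spaces. Then $\Ad(n)$ permutes these root spaces cyclically. Its fixed space in $\fm_O$ has dimension at most one, and a nonzero fixed vector has a nonzero component in each of them. There are no nonzero fixed vectors in $\ft$. Since $\dim\fz(n)\geq r$, each of the $r$ orbits contributes a fixed line.

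Thus $n$ is regular, and $\fz(n)\subset\fm$ projects onto every root space. The sum in the statement is stable under $\Ad(T)$, because $N_w$ is stable under conjugation by $T$. It is therefore a sum of root spaces, and must be $\fm$.
\end{proof}

\begin{definition}[Coxeter pair]
A \textbf{Coxeter pair} is a point of $G^2$ of the form $(a,n)$ or $(n,a)$, where $a\in T$ is regular and $n\in N_w$.
\end{definition}

\begin{remark}\label{rem:types}
The two kinds of Coxeter pair are exchanged by the handle twists
\[
(a,n)\longmapsto(an,n)\longmapsto(an,\,n(an)^{-1})=(an,a^{-1}).
\]
By Lemma \ref{lem:flows}(2), these twists are realized by twist flows.
\end{remark}

\subsection{One Handle}

\begin{lemma}\label{lem:one}
Every Coxeter pair lies in $U_1$. At a Coxeter pair $(a,n)$, the differential of the first projection $\pr_1$ maps $\ker d\mu_1$ onto the left translate $a\fm$.
\end{lemma}

\begin{proof}
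By Remark \ref{rem:types} it is enough to consider $p=(a,n)$. We have $\fz(p)=\ft\cap\fz(n)=0$.

The twist flows for $a_1$ preserve $\pr_1$ and $\cD$, and they carry $p$ to $(a,n')$ for any $n'\in N_w$. Hence $d\pr_1(\cD_p)=d\pr_1(\cD_{(a,n')})$. The twists for $b_1$ show that the right side contains $a\fz(n')$. By Lemma \ref{lem:span}, $d\pr_1(\cD_p)\supset a\fm$.

The twists for $a_1$ give an $r$-dimensional subspace of $\cD_p$ in the kernel of $d\pr_1$. So $\dim\cD_p\geq\dim\fm+r=d$. Since $\ker d\mu_1$ has dimension $d$, both claims follow.
\end{proof}

\subsection{Several Handles}

We need the effect of the twist $\tau_{c_1}(e^{sY})$, for $Y\in\fz(c_1)$, on the first commutator. It replaces $h_1$ by $h_1(s)=a_1e^{sY}x_1e^{-sY}$. Therefore
\begin{equation}\label{eq:variation}
h_1^{-1}h_1'(0)=\Ad(x_1^{-1})Y-Y .
\end{equation}

\begin{lemma}\label{lem:two}
If both handles of $p\in G^4$ are Coxeter pairs, then $p\in U_2$.
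\end{lemma}

\begin{proof}
By Remark \ref{rem:types} we may assume $p=(a,n,n',b)$, where $a,b\in T$ are regular and $n,n'\in N_w$. Put $h=[a,n]$. By Lemma \ref{lem:one}, $\fz(p)=0$ and $\cD_p$ contains the $2d$-dimensional space $\ker dh_1\cap\ker dh_2$. It remains to prove that the subspace
\[
E=h^{-1}\,dh_1(\cD_p)\subset\fg
\]
is all of $\fg$.

The flows of handle twists preserve $h_1$ and $\cD$. So we can compute $E$ at any point obtained from $p$ by such flows. By Lemmas \ref{lem:flows} and \ref{lem:one}, these points include all
\[
(a_1,b_1,n'',b),\qquad n''\in N_w,\quad (a_1,b_1)\in\mu_1^{-1}(h)\text{ close to }(a,n).
\]
At such a point $x_1=a_1^{-1}h$. Let $\eta\in\fg$ be orthogonal to $E$. Equation \eqref{eq:variation} gives
\begin{equation}\label{eq:orthogonal}
\kappa\big(\Ad(x_1)\eta-\eta,\ \nabla f(x_1n'')\big)=0
\end{equation}
for all these points and all invariant functions $f$.

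First take $(a_1,b_1)=(a,n)$. Then $x_1$ is the regular element $x=na^{-1}n^{-1}$ of $T$, and $xn''$ runs through $N_w$. By Lemma \ref{lem:span} the vectors $\nabla f(xn'')$ span $\fm$. Since $\Ad(x)\eta-\eta$ lies in $\fm$, where $\kappa$ is nondegenerate, it vanishes. Thus $\eta\in\ft$.

Now let $X\in\fm$. By Lemma \ref{lem:one} there is a curve in $\mu_1^{-1}(h)$ through $(a,n)$ along which $a_1$ has derivative $aX$. Along this curve $x_1$ has derivative $-Xx$. We differentiate \eqref{eq:orthogonal} and use $\Ad(x)\eta=\eta$. The result is
\[
\kappa\big([X,\eta],\nabla f(xn'')\big)=0 .
\]
As before, this forces $[X,\eta]=0$. Since $X\in\fm$ was arbitrary, every root vanishes on $\eta$, and $\eta=0$.
\end{proof}

\begin{theorem}\label{thm:coxeter}
If every handle of $p\in G^{2m}$ is a Coxeter pair, then $p\in U_m$. In particular $U_m$ is dense in $G^{2m}$.
\end{theorem}

\begin{proof}
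Let $H=(h_1,\dots,h_m)$. By Lemma \ref{lem:one}, $H$ is submersive at $p$, and $\cD_p$ contains $\ker dH$, which has dimension $md$. Apply Lemma \ref{lem:two} to the handles $i$ and $i+1$. It shows that $dH(\cD_p)$ contains every first order variation of $(h_i,h_{i+1})$ that fixes the product $h_ih_{i+1}$ and the other $h_j$. For $1\leq i<m$ these are linearly independent subspaces of dimension $d$. Hence $\dim\cD_p\geq md+(m-1)d$.
\end{proof}

\section{Unirationality}\label{sec:unirational}

The points of Theorem \ref{thm:coxeter} need not be defined over $k$. In this section we place one of them in a family which is unirational over $k$, and then enlarge this family by twisting.

\begin{construction}[Cyclic covers]\label{con:cover}
Define a morphism $\iota\colon R_2\to R_g$ as follows. The first handle of $\iota(a,b,a',b')$ is $(a^{g-1},b)$. The remaining handles are, in order,
\[
(a^ja'a^{-j},\ a^jb'a^{-j}),\qquad j=0,\dots,g-2 .
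\]
Put $h=[a,b]=[a',b']^{-1}$. The identity $[a^{j+1},b]=a[a^j,b]a^{-1}h$ gives
\[
[a^{g-1},b]=(a^{g-2}ha^{2-g})\cdots(aha^{-1})\,h,
\]
so the new tuple satisfies \eqref{eq:relation}.
\end{construction}

\begin{remark}\label{rem:cover}
The map $\iota$ is restriction along an injective homomorphism $\pi_g\to\pi_2$. To see this, regard $a,b,a',b'$ as the generators of $\pi_2$. Consider the kernel of the map $\pi_2\to\Z/(g-1)$ which sends $a$ to $1$ and the other generators to $0$. It is a surface group of genus $g$. It is generated by the $2g$ elements above, because $aba^{-1}=[a',b']^{-1}b$. We get a surjection from $\pi_g$ onto this kernel, which is an isomorphism because surface groups are Hopfian.
\end{remark}

\begin{lemma}\label{lem:seed}
The image of the $k$-morphism $G^2\to R_g$, $(a,b)\mapsto\iota(a,b,b,a)$, meets $R_g^\circ$.
\end{lemma}

\begin{proof}
Take $a\in T$ with $a^{g-1}$ regular, and $b=n\in N_w$. The handles are then $(a^{g-1},n)$ and $(a^jna^{-j},a)$. They are Coxeter pairs, so Theorem \ref{thm:coxeter} applies.
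\end{proof}

\begin{proposition}\label{prop:enlarge}
Let $z\in G(k)$, and let $Y_0\subset\mu_g^{-1}(z)$ be a closed $k$-unirational subvariety which meets $U_g$. Then $Y_0$ is contained in a closed $k$-unirational subvariety of $\mu_g^{-1}(z)$ of dimension $(2g-1)d$.
\end{proposition}

\begin{proof}
Among the closed $k$-unirational subvarieties of $\mu_g^{-1}(z)$ which contain $Y_0$, choose $Y$ of maximal dimension. Let $K=k(Y)$, and let $y\in Y(K)$ be the generic point. Fix $\gamma$ as in Construction \ref{con:twist}. The group $H=Z_{G_K}(\gamma(y))^\circ$ is unirational over $K$ by Theorem \ref{thm:groups}(1). Hence $K(H)$ embeds in a purely transcendental extension of $k$.

Consider the morphism $H\to\mu_g^{-1}(z)$ given by $t\mapsto\tau_\gamma(t)y$. The closure of its image is a $k$-unirational subvariety. It contains $Y$, as we see by taking $t=1$, and so it equals $Y$. Differentiating at $t=1$, we find that each $V_{\gamma,f}$ is tangent to $Y$ at its generic point.

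It follows that these fields, and all their brackets, preserve the ideal of $Y$. At a smooth point $p$ of the nonempty open set $Y\cap U_g$ we obtain $\cD_p\subset T_pY\subset\ker d\mu_g=\cD_p$.
\end{proof}

\begin{theorem}\label{thm:unirational}
Let $G$ be a connected reductive group over a field $k$ of characteristic zero, and let $g\geq2$. The main component of $R_g(G)$ is unirational over $k$. If $k$ is algebraically closed, every component of $R_g(G)$ is unirational.
\end{theorem}

\begin{proof}
Suppose first that $G$ is semisimple and simply connected. Let $Y_0$ be the closure of the image in Lemma \ref{lem:seed}. It is $k$-unirational by Theorem \ref{thm:groups}(1). Proposition \ref{prop:enlarge} and Theorem \ref{thm:li} show that $R_g$ is $k$-unirational.

Next let $k$ be algebraically closed and let $z\in G$ be central. For $n\in N_w$, the map $s\mapsto[s,n]=s\,w(s)^{-1}$ is a surjective endomorphism of $T$. Choose $s$ with $[s,n]=z$. Since $g\geq2$, we can write $s=a_1\cdots a_g$ with all $a_i\in T$ regular. The point $(a_1,n,\dots,a_g,n)$ lies in $U_g\cap\mu_g^{-1}(z)$. By Proposition \ref{prop:enlarge}, $\mu_g^{-1}(z)$ contains a unirational subvariety of dimension $(2g-1)d$.

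Finally let $G$ be reductive. Let $S$ be its connected center, and let $\widetilde G$ be the simply connected cover of its derived group. By Theorem \ref{thm:li}, applied to the derived group, the geometric components of $R_g(G)$ are irreducible. They are the images of the finite maps
\[
S^{2g}\times\mu_g^{-1}(z)\longrightarrow R_g(G),\qquad z\in\ker(\widetilde G\to G),
\]
where $\mu_g$ is formed in $\widetilde G$. The main component corresponds to $z=1$. As $S$ is unirational, the theorem follows from the two cases above.
\end{proof}

\section{Divisors Preserved by Twists}\label{sec:divisors}

A divisor in $R_g\setminus R_g^\circ$ could cut a real component into pieces which twist flows do not connect. In this section we show that such a divisor is cut out by a condition on $h_1$ alone. For $g\geq3$ we then exclude it. We work over $\C$, and use that $\C[G^n]$ is a unique factorization domain whose units are constant, because $G$ is simply connected.

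\subsection{Surfaces with One Boundary Component}

\begin{lemma}\label{lem:horizontal}
Let $m\geq1$. For general $h\in G$, the complement of $U_m$ in $\mu_m^{-1}(h)$ has codimension at least two.
\end{lemma}

\begin{proof}
It is enough to show that an irreducible component $D$ of $G^{2m}\setminus U_m$ of codimension one cannot dominate $G$ under $\mu_m$. Write $D=\{\phi=0\}$ with $\phi$ irreducible. Since $D$ is stable under conjugation and $G$ has no nontrivial characters, $\phi$ is conjugation invariant.

Fix $\gamma$ as in Construction \ref{con:twist}, and let
\[
P=\{p\in G^{2m}:\gamma(p)\in T\text{ is regular},\ \phi(p)\neq0\}.
\]
The function $\gamma$ can be taken as one of $2m$ coordinates on $G^{2m}$; for $\gamma=c_i$ it replaces $a_{i+1}$. So $P$ is an open subset of $T\times G^{2m-1}$. Its conjugates are dense in $G^{2m}$, and in particular it is nonempty and connected.

For $p\in P$, Lemma \ref{lem:flows} shows that the function
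\[
\chi_p(t)=\phi(\tau_\gamma(t)p)/\phi(p)
\]
has no zero on $T$. As $\chi_p(1)=1$, it is a character. It depends continuously on $p$, so it is independent of $p$. Conjugation by $N$ preserves $P$ and $\phi$, so this character is $W$-invariant. It is therefore trivial. We conclude that $V_{\gamma,f}\phi=0$ on $P$, and hence everywhere.

Thus $d\phi$ vanishes on $\cD$. By Theorem \ref{thm:coxeter} and continuity, it vanishes on $\ker d\mu_m$ wherever $\mu_m$ is submersive. So $\phi$ is constant on each component of a general fiber of $\mu_m$. If $D$ dominated $G$, it would contain such a component over a general point of $G$. It would then have dimension $2md$, which is absurd.
\end{proof}

\subsection{Closed Surfaces}

Let $R_g'\subset R_g^{\sm}$ be the open set where $\fz(a_i,b_i)=0$ for every $i$. By Lemma \ref{lem:submersion}, the projection $R'_g\to G^2$ to the first handle is smooth, and so is $h_1\colon R'_g\to G$.

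\begin{lemma}\label{lem:vertical}
Let $g\geq2$, and let $D$ be an irreducible component of $R_g\setminus R_g^\circ$ which has codimension one and meets $R_g'$. Then $D$ is a component of $\{f_0\circ h_1=0\}$ for an irreducible invariant function $f_0$ on $G$. The vector $\eta=\nabla f_0(h_1)$ is nonzero at a general point of $D$. At every point of $D$, and for every invariant function $f$,
\begin{equation}\label{eq:wall}
\kappa\big(\Ad(x_1)\eta-\eta,\ \nabla f(x_1a_2)\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
The fiber of $h_1\colon R_g\to G$ over $h$ is $\mu_1^{-1}(h)\times\mu_{g-1}^{-1}(h^{-1})$. Suppose that $D$ dominates $G$. By Lemma \ref{lem:horizontal}, a general point $p\in D$ lies in $U_1\times U_{g-1}$. So $\cD_p$ contains the tangent space to the fiber of $h_1$. By Lemma \ref{lem:flows}(1) we have $\cD_p\subset T_pD$. Since $dh_1$ is surjective on $T_pD$, we get $T_pD=T_pR_g$, a contradiction.

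Because $h_1$ is smooth on $R'_g$, the closure of $h_1(D)$ is therefore an irreducible hypersurface. It is stable under conjugation, so it is defined by an irreducible invariant function $f_0$, and $df_0\neq0$ at its general point. The twist flows for $c_1$ preserve $D$, so the derivative of $f_0\circ h_1$ along them vanishes on $D$. By \eqref{eq:variation}, this is \eqref{eq:wall}.
\end{proof}

\begin{lemma}\label{lem:reducible}
For $g\geq3$, the complement of $R'_g$ in $R_g$ has codimension at least two.
\end{lemma}

\begin{proof}
The groups $Z_G(X)$, for $0\neq X\in\fg$, form finitely many conjugacy classes, and each has codimension at least two in $G$. The pairs lying in some conjugate of $Z_G(X)$ form a set of dimension at most $d+\dim Z_G(X)\leq2d-2$. It is therefore enough to show that all fibers of $\mu_m$ have dimension at most $(2m-1)d$ when $m=g-1\geq2$. By fixing all but two handles, we reduce to $m=2$.

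Given $h$, partition $G$ into finitely many locally closed sets $S$ such that the dimensions $d_1$ of $\mu_1^{-1}(y)$ and $d_2$ of $\mu_1^{-1}(y^{-1}h)$ are constant for $y\in S$. Exchanging the entries of a pair inverts its commutator. So $R_2$ has subsets of dimension $\dim S+2d_1$ and $\dim S+2d_2$. Both numbers are at most $3d$ by Theorem \ref{thm:li}. Averaging gives $\dim S+d_1+d_2\leq3d$, as required.
\end{proof}

\begin{theorem}\label{thm:codim}
For $g\geq3$, the complement of $R_g^\circ$ in $R_g$ has codimension at least two.
\end{theorem}

\begin{proof}
The complement is a proper closed subset by Lemma \ref{lem:seed}. Suppose that it has a component $D$ of codimension one. By Lemma \ref{lem:reducible}, $D$ meets $R'_g$, so Lemma \ref{lem:vertical} applies. Let $D_1\subset G^2$ be the closure of the projection of $D$ to the first handle. It is an irreducible hypersurface preserved by twist flows. Near a general point of $D$, the set $D$ is defined by the equation $f_0\circ h_1=0$.

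The element $b_1$ is regular at a general point of $D_1$. Otherwise $D_1=G\times D'$ for a hypersurface $D'\subset G$. The twists for $a_1$ would make $D'$ stable under right multiplication by every maximal torus, which is impossible.

Fix a general point $p\in D$. Put $h=h_1(p)$ and $\eta=\nabla f_0(h)\neq0$. We can move $(a_1,b_1)$ slightly inside $\mu_1^{-1}(h)$, move $a_2$ slightly in any direction, and restore \eqref{eq:relation} by adjusting the third handle. The resulting point still lies in $D$. By \eqref{eq:wall}, the vector $\Ad(x_1)\eta-\eta$ is orthogonal to $\fz(c)$ for all regular $c$ in a nonempty open subset of $G$. These Cartan subalgebras span $\fg$. Hence $x_1$ centralizes $\eta$, and so does $a_1=hx_1^{-1}$.

The same conclusion holds for the pair $(a_1t,b_1)$, where $t\in Z_G(b_1)$ is close to the identity. So the torus $Z_G(b_1)$, which contains $b_1$, centralizes $\eta$. We obtain $\eta\in\fz(a_1,b_1)=0$, a contradiction.
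\end{proof}

\section{Real Approximation}\label{sec:real}

In this section $k\subset\R$ is a number field, and $\cQ=\cQ(G)$ denotes the closure of $R_g(G)(k)$ in $R_g(G)(\R)$.

\subsection{The Closure of the Rational Points}

The mechanism of the next lemma is the one used in \cite{AZ}.

\begin{lemma}\label{lem:closure}
The set $\cQ$ has the following properties. The first two hold for any connected semisimple $k$-group $G$.
\begin{enumerate}
\item $\cQ$ is stable under conjugation by $\Gad(\R)$.
\item If $p\in R_g(k)$ and $t\in Z_G(\gamma(p))^\circ(\R)$, then $\tau_\gamma(t)p\in\cQ$.
\item $\cQ\cap R_g^\circ(\R)$ is a nonempty union of connected components of $R_g^\circ(\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from Theorem \ref{thm:groups}(2), applied to $\Gad$ and to $Z_G(\gamma(p))^\circ$. By (2), every real twist flow maps $R_g(k)$ into $\cQ$. By continuity it preserves $\cQ$. Lemma \ref{lem:flows}(3) shows that the intersection in (3) is a union of components. It is nonempty by Lemma \ref{lem:seed}, since $G(k)$ is Zariski dense in $G$.
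\end{proof}

Recall that the complement of a closed semialgebraic subset of codimension at least two in a connected semialgebraic manifold is connected and dense.

\begin{theorem}\label{thm:mazur}
Let $g\geq3$. If a connected component of $R_g^{\sm}(\R)$ contains a point of $R_g^\circ(k)$, then $k$-points are dense in it.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:codim}, the intersection of this component with $R_g^\circ(\R)$ is connected and dense in it. Now apply Lemma \ref{lem:closure}(3).
\end{proof}

\begin{corollary}\label{cor:compact}
Let $g\geq2$. If $G(\R)$ is compact, then $\cQ=R_g(\R)$.
\end{corollary}

\begin{proof}
In this case $R_g(\R)$ is connected, and $R_g^{\sm}(\R)$ is dense in it \cite{Ramanathan}. The mapping class group acts ergodically on $R_g(\R)/G(\R)$ with respect to the Lebesgue measure class on the smooth part \cite{PX}. The closed set $\cQ$ is invariant under conjugation and under automorphisms of $\pi_g$. It has positive measure by Lemma \ref{lem:closure}(3). So it has full measure, and it contains $R_g^{\sm}(\R)$.
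\end{proof}

\begin{example}[A component without rational points]\label{ex:su21}
Let $A$ be a central division algebra of degree three over an imaginary quadratic field $F$, with an involution of the second kind of signature $(2,1)$. Its special unitary group $G$ is a $\Q$-form of $SU(2,1)$. The representations of maximal Toledo invariant form a nonempty union of components of $R_g(\R)$. Each of them is non-abelian and preserves a complex geodesic \cite{Toledo}, so it is reducible on $\C^3$.

On the other hand, every proper $F$-subalgebra of $A$ is commutative. So a non-abelian subgroup of $G(\Q)$ spans $A$, and acts irreducibly on $\C^3$. These components therefore have no rational points. They lie in the singular locus of $R_g$.
\end{example}

\subsection{Hitchin Representations}

From now on $G$ splits over $\R$. Let $\varphi\colon SL_2\to G_\R$ be a principal homomorphism. It induces a homomorphism $\bar\varphi\colon PGL_2\to(\Gad)_\R$.

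\begin{definition}[\cite{Hitchin}]\label{def:hitchin}
Let $G$ be any connected semisimple group which splits over $\R$. A representation $\pi_g\to G(\R)$ is a \textbf{Hitchin representation} if its projection to $\Gad(\R)$ can be deformed to a $\Gad(\R)$-conjugate of $\bar\varphi\circ j$, where $j\colon\pi_g\to PSL_2(\R)$ is discrete and faithful.
\end{definition}

Hitchin representations form a union of connected components of $R_g(\R)$, called Hitchin components. We recall what we need about them. Fix opposite real Borel subgroups $B^\pm$ and a pinning. Let $U^\pm_{>0}$ and $G_{>0}$ be the totally positive semigroups of Lusztig \cite{Lusztig}. We write $y\cdot B$ for $yBy^{-1}$.

\begin{theorem}[Fock--Goncharov \cite{FG}; see also Labourie \cite{Labourie}]\label{thm:positive}
A Hitchin representation has an equivariant map $\xi$ from the circle $\partial\pi_g$ to the variety of real Borel subgroups, with the following properties.
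\begin{enumerate}
\item The image of a nontrivial element of $\pi_g$ is regular. If $e^\pm\in\partial\pi_g$ are the fixed points of this element, then $\xi(e^+)\cap\xi(e^-)$ is the maximal torus containing its image.
\item Up to conjugation by $\Gad(\R)$, the image under $\xi$ of four distinct points in cyclic order has the form
\[
(B^-,\ u_1\cdot B^-,\ u_1u_2\cdot B^-,\ B^+),\qquad u_1,u_2\in U^+_{>0}.
\]
\end{enumerate}
\end{theorem}

The stabilizer of $(B^-,u_1\cdot B^-,B^+)$ is the center of $G$, because $u_1$ has a nonzero coordinate for every simple root. Applying this to the fixed points of the generators of a handle, we see that all Hitchin representations lie in $R_g'(\R)$.

Let $\varrho$ be the sum of the fundamental weights, and let $V$ be the irreducible representation with highest weight $\varrho$. Given a maximal torus, the \emph{extremal coefficients} of $y\in G$ are its matrix coefficients between the one dimensional weight spaces of $V$ whose weights lie in $W\varrho$. For $SL_n$, the next lemma is a transversality theorem of \cite{BCL}.

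\begin{lemma}\label{lem:minors}
Let $p$ be a Hitchin representation. All extremal coefficients of $x_1$ and of $a_2$, with respect to the torus $T=Z_G(h_1)$, are nonzero.
\end{lemma}

\begin{proof}
Let $y$ be $x_1$ or $a_2$. The element $h_1$ is the holonomy of a simple closed curve, and the element of $\pi_g$ giving $y$ is not a power of this curve. So the axes corresponding to $h_1$ and $yh_1y^{-1}$ are disjoint and have four distinct endpoints. By Theorem \ref{thm:positive}, after a conjugation we have
\[
T=B^-\cap B^+,\qquad yTy^{-1}=(u_1\cdot B^-)\cap(u_1u_2\cdot B^-).
\]
By \cite[Theorem 8.7]{Lusztig} there is $u^-\in U^-_{>0}$ with $u_2\cdot B^-=u^-\cdot B^+$. Then $q=u_1u^-$ lies in $G_{>0}$, and $yTy^{-1}=qTq^{-1}$. Thus $y\in qN$.

Up to nonzero scalars, the extremal coefficients of $q$ are products of generalized minors. These are positive on $G_{>0}$ \cite{FZ}. Since $N$ permutes the extremal weight spaces, the lemma follows.
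\end{proof}

For $g\geq3$ the following proposition is a consequence of Theorem \ref{thm:codim}. The proof below also covers genus two.

\begin{proposition}\label{prop:hitchinwalls}
Let $g\geq2$ and let $\cH$ be a Hitchin component. Then $\cH\cap R_g^\circ(\R)$ is connected and dense in $\cH$.
\end{proposition}

\begin{proof}
The set $\cH$ is a connected manifold of dimension $\dim R_g$. It suffices to show that $\cH\setminus R_g^\circ(\R)$ has codimension at least two in it. If it does not, then Hitchin representations are Zariski dense in some component $D$ of $R_g\setminus R_g^\circ$ of codimension one. Lemma \ref{lem:vertical} applies to $D$. Choose a Hitchin representation $p\in D$ at which $\eta\neq0$, and which lies on no other component of $\{f_0\circ h_1=0\}$. Let $T=Z_G(h_1)$, so that $\eta\in\ft$.

Conjugate the first handle of $p$ by $t\in T$, leaving the other handles alone. This gives an irreducible family through $p$ on which $h_1$ is constant, so the family lies in $D$. Along it $c_1=tx_1t^{-1}a_2$. If $t$ moves in the direction $\eta$, the right logarithmic derivative of $c_1$ is $\eta-\Ad(tx_1t^{-1})\eta$. So \eqref{eq:wall}, with $f$ the character of $V$, says that the function
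\[
\Phi(t)=\tr_V(tx_1t^{-1}a_2)
\]
on $T$ has zero derivative in the direction $\eta$. Hence every character of $T$ which occurs in $\Phi$ vanishes on $\eta$.

Let $v\in W$. The only way to write $2v\varrho$ as a difference of two weights of $V$ is $v\varrho-(-v\varrho)$, because all weights have length at most that of $\varrho$. So the coefficient of $2v\varrho$ in $\Phi$ is the product of an extremal coefficient of $x_1$ and an extremal coefficient of $a_2$. It is nonzero by Lemma \ref{lem:minors}. Thus $\eta$ is annihilated by $W\varrho$, which spans $\ft^*$. This contradicts $\eta\neq0$.
\end{proof}

\subsection{A Rational Hitchin Representation}

It remains to find one rational point. We adapt the doubling of a hyperbolic surface along its boundary, which was extended to Hitchin representations by Labourie and McShane \cite{LM}.

\begin{construction}[Twisted doubles]\label{con:double}
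Let $M$ be the $k$-variety of triples $(a,b,t)\in G\times G\times\Gad$ such that $[a,b]$ is regular and $t$ lies in the image of the torus $Z_G([a,b])$. It is a smooth family of tori over a dense open subset of $G^2$. So it is smooth and geometrically irreducible. Define
\[
\delta\colon M\to R_g,\qquad \delta(a,b,t)=\iota(a,\,b,\,tbt^{-1},\,tat^{-1}).
\]
\end{construction}

\begin{lemma}\label{lem:point}
The set $R_g^\circ(k)$ contains a Hitchin representation.
\end{lemma}

\begin{proof}
First we show that $M(k)$ is dense in $M(\R)$. The projection $M(\R)\to G(\R)^2$ is open. So by Theorem \ref{thm:groups}(2), every nonempty open subset of $M(\R)$ meets the fiber over a $k$-point. This fiber is a $k$-torus, and we apply the same theorem to it.

By Lemma \ref{lem:seed}, $\delta^{-1}(R_g^\circ)$ is a nonempty Zariski open subset of $M$. Its real points are open and dense in $M(\R)$, since $M$ is smooth and irreducible. The Hitchin condition is open. It is therefore enough to find one real point of $M$ whose image is a Hitchin representation.

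Let $A,B\in SL_2(\R)$ be standard generators for the holonomy of a hyperbolic one-holed torus with geodesic boundary. Normalize them so that $[A,B]$ is diagonal. The class $J\in PGL_2(\R)$ of $\operatorname{diag}(1,-1)$ acts on the hyperbolic plane as the reflection in the axis of $[A,B]$. Hence
\[
(A,\ B,\ JBJ^{-1},\ JAJ^{-1})
\]
is the holonomy of the doubled surface, a closed hyperbolic surface of genus two. The element $\varphi([A,B])$ is regular, and $\bar\varphi$ maps the diagonal torus of $PGL_2$ into the image of its centralizer. So $(\varphi(A),\varphi(B),\bar\varphi(J))$ lies in $M(\R)$. Its image under $\delta$ is a Hitchin representation, by Remark \ref{rem:cover}.
\end{proof}

\begin{warning}
The element $\bar\varphi(J)$ is not in the identity component of its real torus. The untwisted doubles of Lemma \ref{lem:seed} factor through a free group, so they are never Hitchin, and real twist flows cannot carry them to a Hitchin component. This is why we need Theorem \ref{thm:groups}(2) on all real components of a torus.
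\end{warning}

\begin{theorem}\label{thm:hitchin}
Let $k\subset\R$ be a number field, let $G$ be a connected semisimple $k$-group which splits over $\R$, and let $g\geq2$. Every Hitchin representation $\pi_g\to G(\R)$ is a limit of Hitchin representations with image in $G(k)$.
\end{theorem}

\begin{proof}
Since the Hitchin condition is open, we must show that every Hitchin representation $p$ lies in $\cQ(G)$. Let $\widetilde G$ be the simply connected cover of $G$. By Lemma \ref{lem:point}, some Hitchin component $\cH$ for $\widetilde G$ contains a point of $R_g^\circ(k)$. Proposition \ref{prop:hitchinwalls} and Lemma \ref{lem:closure}(3) give $\cH\subset\cQ(\widetilde G)$. So the image of $\cH$ lies in $\cQ(G)$.

The discrete faithful representations $\pi_g\to PSL_2(\R)$ form two connected components, which are exchanged by $J$. Hence, after conjugating $p$ by an element of $\Gad(\R)$, we can join its projection to $\Gad(\R)$ by a path of representations to the projection of a point of $\cH$. This conjugation is harmless by Lemma \ref{lem:closure}(1). Lift the path to $\widetilde G(\R)^{2g}$, starting in $\cH$. The left side of \eqref{eq:relation} is central along the lift, so it stays equal to $1$. We obtain a point of $\cH$ with the same projection as $p$. Thus $p$ is obtained from a Hitchin representation in $\cQ(G)$ by multiplying its entries by real central elements of $G$.

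It remains to see that multiplying one entry, say $b_i$, by a real central element $z$ preserves the set of Hitchin representations in $\cQ(G)$. By continuity it is enough to consider a Hitchin representation defined over $k$. Then $Z_G(a_i)^\circ$ is a maximal torus, so it contains $z$. The multiplication is the twist $\tau_{a_i}(z)$, and Lemma \ref{lem:closure}(2) applies. The entries $a_i$ are treated in the same way.
\end{proof}

\end{document}
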